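\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

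\title[Frobenius Stability of Lattices]{On Frobenius Stability of Quaternionic Hyperbolic and Hermitian Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study almost representations of finitely presented groups in the unnormalized Frobenius norm. Using Chern--Weil theory, we prove that the class obstructing their correction always has zero cup square. Hence a group is Frobenius stable whenever the cup square has no non-trivial zeros on its second cohomology with unitary coefficients. We verify this condition for cocompact lattices in $Sp(n,1)$ and $SU(2,n)$, $n \geq 3$, where that cohomology does not vanish. We also verify it for cocompact lattices in all simple Hermitian groups of rank at least three, without assuming the congruence subgroup property.
\end{abstract}

\maketitle

\section{\large \bf Introduction}

\subsection{\em Background} \hfill

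\vspace{3mm}

A group is called stable if unitary matrices that almost satisfy its relations are close to matrices that satisfy them exactly, uniformly in the size of the matrices. The notion depends on a norm, and we use the unnormalized Frobenius norm throughout. Voiculescu's matrices \cite{V83} show that $\Z^2$ is not stable. In the other direction, De Chiffre--Glebsky--Lubotzky--Thom \cite{DGLT20} attached to a sequence of almost representations an obstruction class in $H^2(\Gamma, \HH)$, for a certain Hilbert space $\HH$. They deduced that $\Gamma$ is stable if its second cohomology vanishes with all unitary coefficients, and this gave them the first groups that are not Frobenius approximable. See \cite{T18} for a survey.

Their work raised the problem of deciding which lattices in semisimple Lie groups are Frobenius stable. Bader--Lubotzky--Sauer--Weinberger \cite{BLSW23}, using the vanishing theorems of Bader--Sauer \cite{BS23}, proved stability for most lattices of higher rank. For Hermitian groups the K\"ahler class survives in $H^2$. There they apply the vanishing criterion to a central extension and return to the lattice through Deligne's theorem \cite{De78}, which needs the congruence subgroup property. Neither method applies when infinite-dimensional representations of the Lie group have second cohomology. This happens for $Sp(n,1)$, whose cocompact lattices are the classical examples of hyperbolic groups with property (T). To our knowledge, none of these lattices was known to be Frobenius stable.

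In this paper we settle the problem for cocompact lattices in $Sp(n,1)$ with $n \geq 3$, and in several other groups. The idea comes from Ma's work \cite{M23} on $G_2$-orbifolds. There the Chern--Weil formula, paired with a parallel form, shows that every instanton on a bundle with vanishing degree four characteristic class is flat. The same holds for the linearized equation \cite[Lemma 6.3]{M23}. We regard an almost representation as a connection with small curvature. Its degree four characteristic numbers are small integers, so they vanish. Over a quaternionic hyperbolic manifold, the harmonic representative of the obstruction class satisfies the instanton equation of \cite{MS88, GP91}, and Ma's argument then forces it to be zero.

Almost flat bundles go back to Connes--Gromov--Moscovici \cite{CGM90}. Dadarlat \cite{D21} and Glebe \cite{G} used characteristic classes of almost representations to prove that groups are \emph{not} stable. Here we use them to prove stability.

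\subsection{\em Main Results} \hfill

\vspace{3mm}

We write $\|A\| = (\tr A^*A)^{1/2}$ for the Frobenius norm. Let $\Gamma = \langle S \mid R \rangle$ be a finitely presented group and $\mathbb{F}$ the free group on $S$. For homomorphisms $\phi, \psi: \mathbb{F} \to U(d)$ we set
\[
\df(\phi) := \max_{r \in R} \|\phi(r) - 1\|, \qquad \dist(\phi, \psi) := \max_{s \in S} \|\phi(s) - \psi(s)\|.
\]

\begin{dfn}
The group $\Gamma$ is Frobenius stable if for each $\eps > 0$ there is $\delta > 0$, independent of $d$, such that every $\phi$ with $\df(\phi) < \delta$ lies within distance $\eps$ of a representation $\Gamma \to U(d)$. We say it is stable with linear rate if there are $\eps_0, C > 0$, independent of $d$, such that every $\phi$ with $\df(\phi) \leq \eps_0$ lies within distance $C \df(\phi)$ of a representation.
\end{dfn}

\begin{thm}\label{t:lattice}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors. Suppose $G$ has property (T), and no simple factor of its Lie algebra is isomorphic to
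\begin{equation}\label{e:list}
\mathfrak{sp}(2,1), \qquad \mathfrak{so}(2,n), \qquad \mathfrak{sl}_3(\R), \qquad \mathfrak{sl}_3(\C).
\end{equation}
Then every cocompact lattice in $G$ is Frobenius stable with linear rate. In particular, this holds for
\begin{enumerate}
\item $G = Sp(n,1)$ with $n \geq 3$;
\item $G = SU(2,n)$ with $n \geq 3$;
\item $G$ simple of Hermitian type and real rank at least three.
\end{enumerate}
\end{thm}

For simple $G$, the cases (1)--(3) are the ones that go beyond \cite{DGLT20, BLSW23}, with (3) being new when the congruence subgroup property is not known. For the other non-Hermitian simple groups in the theorem, the second cohomology vanishes and the earlier criterion applies.

Theorem \ref{t:lattice} follows from a criterion valid for all finitely presented groups. Let $\HH$ be an orthogonal representation of $\Gamma$ on a real Hilbert space. The cup product followed by the inner product defines a quadratic map
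\[
q: H^2(\Gamma, \HH) \longrightarrow H^4(\Gamma, \R), \qquad q(x) = \langle x \smile x \rangle.
\]
All cohomology groups here are the ordinary, unreduced ones.

\begin{dfn}
We say $\Gamma$ is anisotropic if, for every orthogonal representation $\HH$, the only class $x \in H^2(\Gamma, \HH)$ with $q(x) = 0$ is $x = 0$.
\end{dfn}

\begin{thm}\label{t:criterion}
A finitely presented anisotropic group is Frobenius stable with linear rate.
\end{thm}

A group whose second cohomology always vanishes is anisotropic, so this contains the criterion of \cite{DGLT20}. The next result shows that the older criterion cannot be made to work for the groups in (1) and (2), even after passing to a central extension.

\begin{prop}\label{p:nonzero}
Let $\Gamma$ be a torsion-free cocompact lattice in $Sp(n,1)$ or $SU(2,n)$, $n \geq 3$. There is a unitary representation $\HH$ of $\Gamma$ such that $H^2(\tilde{\Gamma}, \HH) \neq 0$ for every central extension $\tilde{\Gamma}$ of $\Gamma$, including $\Gamma$ itself.
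\end{prop}

We do not decide stability for the four families in \eqref{e:list}, and we do not treat non-uniform lattices. Remark \ref{r:limits} explains where the argument stops.

\subsection{\em Outline} \hfill

\vspace{3mm}

Section \ref{s2} collects the linear algebra and the facts about Hilbert coefficients that we need. In Section \ref{s3} we realize the obstruction class as a limit of curvature forms and prove Theorem \ref{t:criterion}. In Section \ref{s4} we show that harmonic $2$-forms over the relevant locally symmetric spaces are linearized instantons, and deduce Theorem \ref{t:lattice}. Section \ref{s5} contains the proof of Proposition \ref{p:nonzero} and examples.

\section{\large \bf Preliminaries}\label{s2}

\subsection{\em Linear Algebra of Instantons} \hfill

\vspace{3mm}

Let $\omega$ be the standard K\"ahler form on $\C^N$, $N \geq 2$. A real $2$-form decomposes orthogonally as $\beta = t\omega + \beta' + \beta_0$, where $\beta'$ has type $(2,0)+(0,2)$ and $\beta_0$ is primitive of type $(1,1)$. Since $\star(\omega^2/2) = \omega^{N-2}/(N-2)!$, the Hodge--Riemann relations read
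\begin{equation}\label{e:HR}
\big\langle \beta \wedge \beta, \tfrac{1}{2}\omega^2 \big\rangle = N(N-1)t^2 + |\beta'|^2 - |\beta_0|^2.
\end{equation}

On $\mathbb{H}^n$ we have three K\"ahler forms $\omega_1, \omega_2, \omega_3$. Write $E$ and $H$ for the standard complex representations of $Sp(n)$ and $Sp(1)$. For $n \geq 2$, the $2$-forms split into three inequivalent irreducible representations of $Sp(n)Sp(1)$:
\begin{equation}\label{e:split}
\Lambda^2 \otimes \C = S^2E \;\oplus\; S^2H \;\oplus\; (\Lambda^2_0E \otimes S^2H).
\end{equation}
The real part of $S^2E$ is $\mathfrak{sp}(n)$. It consists of the forms that are primitive of type $(1,1)$ for all three complex structures. A quaternionic instanton is a connection whose curvature lies in this summand \cite{MS88, GP91}.

\begin{lem}\label{l:linear}
Define a subspace $W \subset \Lambda^2$ and a $4$-form $\Theta$ as follows.
\begin{enumerate}
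\item On $\C^N$, let $W = \{\beta : \beta_0 = 0\}$ and $\Theta = \frac{1}{2}\omega^2$.
\item On $\mathbb{H}^n$, let $W = \mathfrak{sp}(n)$ and $\Theta = -\frac{1}{6}(\omega_1^2 + \omega_2^2 + \omega_3^2)$.
\end{enumerate}
Then $W$ and $\Theta$ are invariant under $U(N)$, respectively $Sp(n)Sp(1)$, and
\begin{equation}\label{e:pos}
\langle \beta \wedge \beta, \Theta \rangle \geq |\beta|^2, \qquad \forall \; \beta \in W.
\end{equation}
\end{lem}

\begin{proof}
In (1), use \eqref{e:HR} and $|t\omega|^2 = Nt^2$. In (2), the group $Sp(n)$ fixes each $\omega_a$ and $Sp(1)$ rotates the triple, so $\Theta$ is invariant. Adding up \eqref{e:HR} for the three complex structures gives equality in \eqref{e:pos}.
\end{proof}

\subsection{\em Cohomology with Hilbert Coefficients} \hfill

\vspace{3mm}

Let $Y$ be a closed connected manifold and $\rho: \pi_1(Y) \to \Gamma$ a homomorphism. An orthogonal representation $\HH$ of $\Gamma$ defines a flat Hilbert bundle over $Y$. The Poincar\'e lemma and partitions of unity are available for smooth $\HH$-valued forms. So the de Rham theorem holds with the usual proof \cite{BT82}, and it matches the wedge product with the cup product. Thus if a closed form $f \in \Omega^2(Y, \HH)$ represents $\pm\rho^*x$, then the real $4$-form $\langle f \wedge f \rangle$ represents $\rho^*q(x)$.

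\begin{lem}\label{l:comm}
Suppose a finite index subgroup of $\Gamma$, or the quotient of $\Gamma$ by a finite normal subgroup $Z$, is anisotropic. Then so is $\Gamma$.
\end{lem}

\begin{proof}
Restriction to a finite index subgroup commutes with $q$, and it is injective by the transfer. In the second case, inflation commutes with $q$ and gives isomorphisms $H^2(\Gamma/Z, \HH^Z) \simeq H^2(\Gamma, \HH)$ and $H^4(\Gamma/Z, \R) \simeq H^4(\Gamma, \R)$.
\end{proof}

We fix a non-principal ultrafilter $\UU$ on $\mathbb{N}$. The ultraproduct of Hilbert spaces $\HH_m$ is the Hilbert space of bounded sequences $(v_m)$ modulo those with $\lim_{\UU}\|v_m\| = 0$. We write $[v_m]$ for the class of a sequence.

Suppose $f_m$ are smooth $\HH_m$-valued forms on an open subset of a chart, and each derivative is bounded uniformly in $m$. Then $f(y) := [f_m(y)]$ is a smooth form with values in the ultraproduct, and $df = [df_m]$. This follows from Taylor's formula, whose remainder is bounded independently of $m$. For such sequences $\lim_{\UU}$ also commutes with integration over compact sets, by equicontinuity.

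\section{\large \bf Gauge Theory of Almost Representations}\label{s3}

In this section $\Gamma = \langle S \mid R \rangle$ is any finitely presented group, and $\phi_m: \mathbb{F} \to U(d_m)$ is a sequence with
\[
0 < \eps_m := \df(\phi_m) \longrightarrow 0.
\]
We often drop the index $m$, and we ignore finitely many of its values when necessary. The symbol $O(\eps^l)$ denotes a term whose Frobenius norm is at most $C\eps_m^l$, with $C$ independent of $m$. We use freely the inequalities
\[
\|AB\| \leq \|A\|_{\mathrm{op}}\|B\| \leq \|A\|\|B\|, \qquad |\tr AB| \leq \|A\|\|B\|,
\]
whose constants do not involve the size of the matrices.

\subsection{\em The Obstruction Class} \hfill

\vspace{3mm}

The material of this subsection is due to \cite{DGLT20}. We include the proofs to fix notation.

Let $\mathcal{N}$ be the kernel of $\mathbb{F} \to \Gamma$. Each $w \in \mathcal{N}$ is a product of conjugates of relators and their inverses, so $\phi(w) = 1 + O(\eps)$. Let $\HH$ be the ultraproduct of the spaces $\uu(d_m)$, with inner product $\langle X, X' \rangle = -\tr XX'$. The group $\mathbb{F}$ acts orthogonally on $\HH$ through $\Ad\phi_m$. The subgroup $\mathcal{N}$ acts trivially, so $\HH$ is a representation of $\Gamma$. The map
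\[
\lambda: \mathcal{N} \longrightarrow \HH, \qquad \lambda(w) := [\eps_m^{-1} \log \phi_m(w)],
\]
is a homomorphism, because $\log\phi(ww') = \log\phi(w) + \log\phi(w') + O(\eps^2)$. It is equivariant under conjugation by $\mathbb{F}$. Choose a section $\sigma: \Gamma \to \mathbb{F}$ with $\sigma(1) = 1$, and put
\[
\alpha(g,h) := \lambda\big(\sigma(g)\sigma(h)\sigma(gh)^{-1}\big).
\]
This is the image under $\lambda$ of the $2$-cocycle of the extension $\mathbb{F}/[\mathcal{N},\mathcal{N}] \to \Gamma$. We call $[\alpha] \in H^2(\Gamma, \HH)$ the obstruction class of the sequence.

\begin{lem}\label{l:correct}
If $[\alpha] = 0$, there are homomorphisms $\psi_m: \mathbb{F} \to U(d_m)$ with
\[
\dist(\phi_m, \psi_m) = O(\eps_m), \qquad \lim_{\UU} \df(\psi_m)/\eps_m = 0.
\]
\end{lem}

\begin{proof}
Write $\alpha(g,h) = \beta(g) + g\beta(h) - \beta(gh)$. The formula
\[
\xi(w\sigma(g)) := \lambda(w) + \beta(g), \qquad w \in \mathcal{N}, \; g \in \Gamma,
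\]
defines a crossed homomorphism $\xi: \mathbb{F} \to \HH$ extending $\lambda$. For $s \in S$, represent $\xi(s)$ by a bounded sequence $\xi_m(s) \in \uu(d_m)$. Extend $\xi_m$ to a crossed homomorphism of $\mathbb{F}$ for the action $\Ad\phi_m$. Then $\xi(w) = [\xi_m(w)]$ for all $w \in \mathbb{F}$.

Set $\psi_m(s) := \exp(-\eps_m\xi_m(s))\phi_m(s)$. Induction on word length gives
\[
\psi_m(w) = \big(1 - \eps_m\xi_m(w) + O(\eps^2)\big)\phi_m(w).
\]
For $r \in R$ we get $\psi_m(r) - 1 = \log\phi_m(r) - \eps_m\xi_m(r) + O(\eps^2)$. Therefore
\[
\lim_{\UU}\|\psi_m(r) - 1\|/\eps_m = \|\lambda(r) - \xi(r)\| = 0. \qedhere
\]
\end{proof}

\subsection{\em Connections with Small Curvature} \hfill

\vspace{3mm}

Fix a closed connected manifold $Y$ and a homomorphism $\rho: \pi_1(Y) \to \Gamma$. Choose a finite good cover $\{U_i\}_{i \in I}$ by sets that are relatively compact in charts. Let $g_{ij} \in \Gamma$ be constant transition functions for the principal $\Gamma$-bundle given by $\rho$. Put $u_{ij} := \phi(\sigma(g_{ij}))$. Whenever $U_i \cap U_j \cap U_k \neq \emptyset$, we have
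\begin{equation}\label{e:cocycle}
u_{ij}u_{jk} = \exp(\eps\alpha_{ijk})u_{ik},
\end{equation}
where $\alpha_{ijk} \in \uu(d_m)$ is a bounded sequence with class $\alpha(g_{ij}, g_{jk}) \in \HH$. These classes form a \v{C}ech cocycle representing $\rho^*[\alpha]$.

For matrix-valued forms, $O(\eps^l)$ will mean that the bound holds for every derivative, with a constant depending on the order of the derivative. The next lemma is the construction of \cite{CGM90}, with estimates in the Frobenius norm.

\begin{lem}\label{l:bundle}
For large $m$ there is a Hermitian bundle $\mathcal{E}_m \to Y$ of rank $d_m$, with a unitary connection and unitary frames over the sets $U_i$, whose transition functions and connection forms satisfy
\[
t_{ij} = u_{ij} + O(\eps), \qquad A_i = O(\eps).
\]
\end{lem}

\begin{proof}
Choose smooth real functions $\chi_i$ supported in $U_i$ with $\sum \chi_i^2 = 1$. Over $U_i$ define
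\[
T_i: \C^d \longrightarrow (\C^d)^{I}, \qquad T_iv := (\chi_k u_{ki}v)_{k \in I},
\]
where the $k$-th entry is zero if $U_k \cap U_i = \emptyset$. Then
\[
T_i^*T_i = \sum_k \chi_k^2 = 1, \qquad T_i^*dT_i = \sum_k \chi_k d\chi_k = 0.
\]
All derivatives of $T_i$ are bounded in operator norm, uniformly in $m$. By \eqref{e:cocycle}, we have $T_j = T_iu_{ij} + O(\eps)$ on $U_i \cap U_j$. So the self-adjoint matrix $P := \sum_j \chi_j^2 T_jT_j^*$, which is defined on all of $Y$, satisfies
\[
P = P_i + O(\eps) \quad \text{on } U_i, \qquad P_i := T_iT_i^*.
\]
Here $P_i$ is an orthogonal projection of rank $d$. For large $m$ the spectrum of $P$ lies within $1/4$ of $\{0,1\}$. Let $\Pi$ be the spectral projection for the part near $1$. Then
\[
\Pi - P_i = \frac{1}{2\pi \sqrt{-1}}\oint_{|z-1| = 1/2} (z - P)^{-1}(P - P_i)(z - P_i)^{-1}dz = O(\eps),
\]
since both resolvents and their derivatives are bounded in operator norm.

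Let $\mathcal{E}_m$ be the image of $\Pi$, with the connection $\Pi \circ d$. We have $T_i^*\Pi T_i = 1 + O(\eps)$. By the binomial series, the same holds for its inverse square root. Hence
\[
S_i := \Pi T_i(T_i^*\Pi T_i)^{-1/2} = T_i + O(\eps)
\]
is a unitary frame of $\mathcal{E}_m$ over $U_i$. In these frames
\[
t_{ij} = S_i^*S_j = T_i^*T_j + O(\eps) = u_{ij} + O(\eps),
\]
and $A_i = S_i^*dS_i = T_i^*dT_i + O(\eps) = O(\eps)$.
\end{proof}

\begin{lem}\label{l:curv}
Let $F_m$ be the curvature of this connection, written in the frames $S_i$. Then $F_m = O(\eps)$. The local forms $[F_m/\eps_m]$ patch to a closed form $f \in \Omega^2(Y, \HH)$ representing $\pm\rho^*[\alpha]$.
\end{lem}

\begin{proof}
Write $t_{ij} = \exp(\eps b_{ij})u_{ij}$ and $A_i = \eps a_i$, where $b_{ij}$ and $a_i$ take values in $\uu(d_m)$ and are $O(1)$. We expand the identities
\[
t_{ij}t_{jk} = t_{ik}, \qquad t_{ij}A_jt_{ij}^{-1} - A_i = dt_{ij}\,t_{ij}^{-1}, \qquad F|_{U_i} = dA_i + A_i \wedge A_i
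\]
to first order in $\eps$. With the help of \eqref{e:cocycle} we obtain
\begin{align*}
\Ad(u_{ij})b_{jk} - b_{ik} + b_{ij} &= -\alpha_{ijk} + O(\eps), \\
\Ad(u_{ij})a_j - a_i &= db_{ij} + O(\eps), \\
\eps^{-1}F|_{U_i} &= da_i + O(\eps).
\end{align*}
Pass to the ultraproduct, where $\Ad(u_{ij})$ becomes the action of $g_{ij}$. Let $\delta$ be the \v{C}ech differential for the flat bundle. We get smooth $\HH$-valued cochains $b$ and $a$ with
\[
\delta b = -\rho^*\alpha, \qquad \delta a = db, \qquad f|_{U_i} = da_i.
\]
The second identity shows that $f$ is globally defined. The three identities together say that $f$ corresponds to $\pm\rho^*[\alpha]$ under the \v{C}ech--de Rham isomorphism.
\end{proof}

\subsection{\em The Cup Square} \hfill

\vspace{3mm}

\begin{thm}\label{t:square}
The obstruction class of any sequence $\phi_m$ as above satisfies
\[
q([\alpha]) = 0 \in H^4(\Gamma, \R).
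\]
\end{thm}

\begin{proof}
By Thom's theorem \cite{T54}, the group $H_4(\Gamma, \Q)$ is spanned by the classes $\rho_*[Y]$, where $Y$ is a closed connected oriented $4$-manifold and $\rho: \pi_1(Y) \to \Gamma$ is a homomorphism. Fix such a pair. The Chern--Weil formula gives
\begin{equation}\label{e:CW}
\int_Y \tr(F_m \wedge F_m) = 4\pi^2 \big\langle 2c_2(\mathcal{E}_m) - c_1(\mathcal{E}_m)^2, [Y] \big\rangle \in 4\pi^2\Z.
\end{equation}
Since $F_m = O(\eps)$ in the Frobenius norm, the left side is at most $C\eps_m^2$ in absolute value. So it is exactly zero for all large $m$. By Lemma \ref{l:curv},
\[
\langle q([\alpha]), \rho_*[Y] \rangle = \int_Y \langle f \wedge f \rangle = -\lim_{\UU} \eps_m^{-2}\int_Y \tr(F_m \wedge F_m) = 0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:criterion}]
We claim that there are $\eps_0, C > 0$ such that every $\phi$ with $\df(\phi) \leq \eps_0$ admits a $\psi$ with
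\[
\dist(\phi, \psi) \leq C\df(\phi), \qquad \df(\psi) \leq \tfrac{1}{2}\df(\phi).
\]
Otherwise we can find $\phi_m$ with $0 < \eps_m \leq 1/m$ such that every $\psi$ within distance $m\eps_m$ of $\phi_m$ has $\df(\psi) > \eps_m/2$. The obstruction class of this sequence has zero cup square by Theorem \ref{t:square}. As $\Gamma$ is anisotropic, the class vanishes. Lemma \ref{l:correct} then contradicts the choice of $\phi_m$.

Applying the claim repeatedly gives a Cauchy sequence in $U(d)^S$. Its limit has defect zero and lies within distance $2C\df(\phi)$ of $\phi$.
\end{proof}

\section{\large \bf Harmonic Forms over Locally Symmetric Spaces}\label{s4}

In this section we prove that the lattices in Theorem \ref{t:lattice} are anisotropic. By Lemma \ref{l:comm} and Selberg's lemma, we may assume that $G$ has trivial center and $\Gamma$ is torsion-free. Let $K \subset G$ be a maximal compact subgroup and $\g = \mathfrak{k} \oplus \p$ the Cartan decomposition. We identify $\p$ with $\p^*$ by the Killing form. The manifold
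\[
M := \Gamma \backslash G/K
\]
is closed, oriented and aspherical. So its twisted cohomology is that of $\Gamma$.

\subsection{\em Harmonic Representatives} \hfill

\vspace{3mm}

With infinite-dimensional coefficients, a non-zero cohomology class need not have a harmonic representative. In degree two, property (T) removes this difficulty.

\begin{lem}\label{l:hodge}
For every orthogonal representation $\HH$, each class in $H^2(\Gamma, \HH)$ is represented by a smooth harmonic form on $M$.
\end{lem}

\begin{proof}
Fix a smooth triangulation of $M$. Its cochain groups $C^i(\HH)$ are finite sums of copies of $\HH$, and the differentials $\partial$ are bounded.

We first show that $\partial: C^1(\HH) \to C^2(\HH)$ has closed range. If not, there are unit vectors $a_m$ orthogonal to its kernel with $\partial a_m \to 0$. Then $[a_m]$ is a $1$-cocycle with values in the ultrapower of $\HH$. The lattice $\Gamma$ has property (T), so its first cohomology vanishes in every orthogonal representation \cite[Theorems 1.7.1 and 2.12.4]{BHV08}. Thus $[a_m] = [\partial v_m]$ for a bounded sequence $v_m \in C^0(\HH)$. This gives the contradiction
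\[
1 = \lim_{\UU}\langle a_m, \partial v_m \rangle = 0.
\]

Now let $f \in \Omega^2(M, \HH)$ be closed, and let $h$ be its $L^2$-projection to the kernel of the Hodge Laplacian $\Delta$. In a flat trivialization, $\Delta$ acts separately on each coordinate with respect to an orthonormal basis of $\HH$. So the usual elliptic estimates hold. By the spectral theorem, $e^{-t\Delta}f \to h$ in the graph norm of every power of $\Delta$. Hence the convergence is in $C^{\infty}$, and $h$ is smooth. The forms
\[
f - e^{-t\Delta}f = d\int_0^t d^*e^{-s\Delta}f\,ds
\]
are exact. Integrating over simplices, we see that the cochain defined by $f - h$ is a limit of coboundaries. By the first step it is a coboundary.
\end{proof}

\subsection{\em The Instanton Condition} \hfill

\vspace{3mm}

Write $G = \prod_a G_a$ as a product of simple groups, and $K = \prod_a K_a$, $\p = \bigoplus_a \p_a$ accordingly. If $G_a$ is Hermitian, or has Lie algebra $\mathfrak{sp}(n,1)$, take $W_a \subset \Lambda^2\p_a$ and $\Theta_a \in \Lambda^4\p_a$ as in Lemma \ref{l:linear}. Otherwise put $W_a = 0$ and $\Theta_a = 0$. Then
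\[
W := \bigoplus_a W_a \subset \Lambda^2\p, \qquad \Theta := \sum_a \Theta_a \in \Lambda^4\p
\]
are $K$-invariant and satisfy \eqref{e:pos}. They define a parallel subbundle of $\Lambda^2T^*M$ and a parallel $4$-form on $M$, which we denote by the same letters.

We will show that harmonic $2$-forms take values in $W$. For $Sp(n,1)$ and trivial coefficients, compare Semmelmann--Weingart \cite{SW02}. We use the following form of the Vogan--Zuckerman classification.

Suppose $G$ is simple, and let $\mathfrak{t}$ be a Cartan subalgebra of $\mathfrak{k}$. For $x \in \sqrt{-1}\,\mathfrak{t}$, let $\uu_x \subset \p_{\C}$ be the sum of the eigenspaces of $\ad x$ with positive eigenvalue, and put $r(x) := \dim \uu_x$. The line $\Lambda^{r(x)}\uu_x$ generates an irreducible representation $\tau_x$ of $K$.

\begin{thm}[{\cite[Theorems 3.3, 4.1, 8.1, Corollary 3.7, Table 8.2]{VZ84}}]\label{t:VZ}
Let $\pi$ be an irreducible unitary representation of the simple group $G$. Suppose the Casimir element acts on $\pi$ by zero and $\Hom_K(\Lambda^*\p, \pi) \neq 0$. Then there is $x \in \sqrt{-1}\,\mathfrak{t}$ such that the following hold.
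\begin{enumerate}
\item The only $K$-type common to $\pi$ and $\Lambda^*\p_{\C}$ is $\tau_x$.
\item $\Hom_K(\Lambda^i\p, \pi) = 0$ for $i < r(x)$.
\item Either $r(x) = 0$ and $\pi$ is trivial, or $r(x) \geq 3$, or $\g$ is isomorphic to one of
\[
\mathfrak{so}(n,1), \ \mathfrak{su}(n,1), \ \mathfrak{sp}(n,1), \ \mathfrak{so}(2,n), \ \mathfrak{su}(2,n), \ \mathfrak{sl}_3(\R), \ \mathfrak{sl}_3(\C).
\]
\end{enumerate}
\end{thm}

For (3), one has $r(x) \geq \operatorname{rank}_{\R}G$ when $\pi$ is non-trivial, so the table is only needed in real rank one and two.

\begin{lem}\label{l:types}
Let $G$ be as in Theorem \ref{t:lattice}. Let $\pi$ be an irreducible unitary representation on which the Casimir element acts by zero, and let $W^{\perp}$ be the orthogonal complement of $W$ in $\Lambda^2\p$. Then $\Hom_K(W^{\perp}, \pi) = 0$.
\end{lem}

\begin{proof}
We may assume $\Hom_K(\Lambda^*\p, \pi) \neq 0$. Suppose first that $G$ is simple. We prove the stronger statement
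\begin{equation}\label{e:both}
\Hom_K(\p, \pi) = 0, \qquad \Hom_K(W^{\perp}, \pi) = 0.
\end{equation}
Take $x$ as in Theorem \ref{t:VZ}. If $r(x) \geq 3$, then \eqref{e:both} follows from (2). If $r(x) = 0$, then $\tau_x$ is trivial. There is no invariant vector in $\p$. The only invariant $2$-forms are the multiples of the K\"ahler form in the Hermitian case, and these lie in $W$. So \eqref{e:both} follows from (1).

Property (T) excludes $\mathfrak{so}(n,1)$ and $\mathfrak{su}(n,1)$, and we have $\mathfrak{su}(2,2) \simeq \mathfrak{so}(2,4)$. By (3) and \eqref{e:list}, two cases remain in which $r(x) \in \{1,2\}$ is possible.

\vspace{2mm}

{\noindent \bf Case (1)} Suppose $\g = \mathfrak{sp}(n,1)$ with $n \geq 3$. Then $\p_{\C} = E \otimes H$. In the standard coordinates $x = (x_1, \dots, x_n; y)$, the eigenvalues of $\ad x$ on $\p_{\C}$ are $\pm x_i \pm y$. If $y \neq 0$, each index $i$ contributes at least one positive eigenvalue, and $r(x) \geq n \geq 3$. So $y = 0$, and $r(x)$ is twice the number of non-zero $x_i$. Hence $r(x) = 2$ and $\uu_x = e \otimes H$ for a weight vector $e \in E$. The line $\Lambda^2\uu_x = e^2 \otimes \Lambda^2H$ generates $\tau_x = S^2E$. By \eqref{e:split}, this type does not occur in $W^{\perp}$.

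\vspace{2mm}

{\noindent \bf Case (2)} Suppose $\g = \mathfrak{su}(2,n)$ with $n \geq 3$. Write $x = (x_1, x_2; y_1, \dots, y_n)$. The eigenvalues of $\ad x$ are $x_i - y_k$ on $\p^{1,0}$ and their negatives on $\p^{0,1}$. If $x_1 \neq x_2$, each index $k$ contributes at least one positive eigenvalue, and $r(x) \geq n \geq 3$. So $x_1 = x_2$, and $r(x)$ is twice the number of $y_k$ different from $x_1$. Hence $r(x) = 2$, and $\uu_x$ lies entirely in $\p^{1,0}$ or entirely in $\p^{0,1}$. The center of $K$ therefore acts non-trivially on $\tau_x$. It acts trivially on $W^{\perp}$, which consists of $(1,1)$-forms.

\vspace{2mm}

In both cases $r(x) = 2$, so \eqref{e:both} follows from parts (1) and (2) of Theorem \ref{t:VZ}.

In general, write $\pi = \bigotimes_a \pi_a$. Since $\pi$ is unitary with zero Casimir, its $(\g, K)$-cohomology is $\Hom_K(\Lambda^*\p, \pi) \neq 0$ \cite[II.3.1]{BW00}. By Wigner's lemma \cite[I.4.1]{BW00}, it has trivial infinitesimal character. So the Casimir element of each $G_a$ acts on $\pi_a$ by zero. Now
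\[
W^{\perp} = \bigoplus_a W_a^{\perp} \oplus \bigoplus_{a < b} \p_a \otimes \p_b,
\]
and \eqref{e:both} for the factors shows that no summand admits a non-zero $K$-map to $\pi$.
\end{proof}

\begin{prop}\label{p:instanton}
For every orthogonal representation $\HH$ of $\Gamma$, each harmonic form $h \in \Omega^2(M, \HH)$ is a section of $W \otimes \HH$.
\end{prop}

\begin{proof}
The values of the lift of $h$ to $G/K$ span a separable invariant subspace, so we may assume $\HH$ is separable. Let $V$ be the unitary representation of $G$ induced from $\HH \otimes \C$. Lifting to $G$ turns $h$ into a $K$-map
\[
\tilde{h}: \Lambda^2\p_{\C} \longrightarrow V^{\infty}.
\]
By Kuga's lemma \cite[II.2.5]{BW00}, harmonicity means that the Casimir element $\mathcal{C}$ annihilates the image of $\tilde{h}$.

Suppose $\tilde{h}$ is non-zero on an irreducible $K$-submodule $\tau \subset W^{\perp}_{\C}$. Then $V^{\infty}$ contains a vector $v \neq 0$ of type $\tau$ with $\mathcal{C}v = 0$. Decompose $V = \int^{\oplus} \pi_t \,dt$ into irreducible representations, and write $v = (v_t)$. For almost all $t$, the vector $v_t$ lies in the $\tau$-isotypic part of $\pi_t$.

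Let $c_t$ be the Casimir eigenvalue of $\pi_t$, and let $\varphi_l \in C_c^{\infty}(G)$ be an approximate identity. The function $\mathcal{C}\varphi_l$ acts as zero on $v$, and as $c_t\pi_t(\varphi_l)$ on $\pi_t$. So $c_t\pi_t(\varphi_l)v_t = 0$ for all $l$ and almost all $t$. Letting $l \to \infty$ gives $c_tv_t = 0$. Thus some $\pi_t$ has zero Casimir and contains $\tau$. This contradicts Lemma \ref{l:types}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lattice}]
Cocompact lattices in $G$ are finitely presented. By Theorem \ref{t:criterion}, it suffices to show that $\Gamma$ is anisotropic, and we keep the reductions made at the start of this section.

Let $x \in H^2(\Gamma, \HH)$ satisfy $q(x) = 0$. By Lemma \ref{l:hodge} it has a harmonic representative $h$, and the $4$-form $\langle h \wedge h \rangle$ is exact. By Proposition \ref{p:instanton}, the form $h$ takes values in $W$. We apply \eqref{e:pos} at each point to the coordinates of $h$ in an orthonormal basis of the fiber, and sum. This gives
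\[
\int_M |h|^2 \vol \leq \int_M \langle h \wedge h \rangle \wedge \star\Theta.
\]
The form $\star\Theta$ is parallel, hence closed. So the right side vanishes by Stokes' theorem. Therefore $h = 0$ and $x = 0$.
\end{proof}

\section{\large \bf Non-Vanishing and Examples}\label{s5}

\subsection{\em Non-Vanishing of the Second Cohomology} \hfill

\vspace{3mm}

\begin{proof}[Proof of Proposition \ref{p:nonzero}]
In each of the two cases in the proof of Lemma \ref{l:types}, there is an element $x$ with $r(x) = 2$. By \cite{VZ84} and Vogan's unitarity theorem \cite{V84}, there is a corresponding non-trivial irreducible unitary representation $\pi$ with zero Casimir and a non-zero $K$-map $\eta: \Lambda^2\p \to \pi$. Let $\HH$ be the restriction of $\pi$ to $\Gamma$.

The map $\eta$ defines a non-zero $G$-equivariant $\HH$-valued $2$-form on $G/K$, which is harmonic by Kuga's lemma. It descends to $M$. A non-zero harmonic form is not exact, so $H^2(\Gamma, \HH) \neq 0$.

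By the Howe--Moore theorem, $\HH^{\Gamma} = 0$. Let $\tilde{\Gamma} \to \Gamma$ be a central extension with kernel $Z$. In the exact sequence
\[
\Hom(Z, \HH^{\Gamma}) \longrightarrow H^2(\Gamma, \HH) \longrightarrow H^2(\tilde{\Gamma}, \HH),
\]
the first term is zero. Hence $H^2(\tilde{\Gamma}, \HH) \neq 0$.
\end{proof}

\subsection{\em Examples} \hfill

\vspace{3mm}

\begin{exm}
Let $\mathcal{O}$ be the ring of Hamilton quaternions with coefficients in $\Z[\sqrt{2}]$. For $n \geq 3$, let $\Gamma \subset GL_{n+1}(\mathcal{O})$ be the group preserving the Hermitian form
\[
|z_1|^2 + \dots + |z_n|^2 - \sqrt{2}\,|z_0|^2.
\]
The Galois conjugate form is definite, so $\Gamma$ is a cocompact lattice in $Sp(n,1)$. It is a hyperbolic group with property (T). By Theorem \ref{t:lattice}, it is Frobenius stable, and so is each of its finite index subgroups.
\end{exm}

\begin{exm}
Let $\Gamma \subset SU(p,p')$, with $p \geq 2$ and $p' \geq 3$, be a cocompact arithmetic lattice defined by a division algebra of degree $p+p'$ with an involution of the second kind. The congruence subgroup problem for anisotropic groups of type $A$ is a long-standing open case; see \cite{PR08}. Theorem \ref{t:lattice} shows that $\Gamma$ is Frobenius stable whatever its answer.
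\end{exm}

\begin{exm}
The clock and shift matrices of size $d$ define an almost representation of $\Z^2$ with defect $\sqrt{d}\,|e^{2\pi\sqrt{-1}/d} - 1| \to 0$. The associated bundle over $T^2$ has first Chern number $\pm 1$. This is possible because $\tr F$ is only bounded by $\sqrt{d}\,\|F\|$. In degree four, the bound $|\tr(F \wedge F)| \leq C\|F\|^2$ does not involve $d$, which is why \eqref{e:CW} can be used. For $\Z^2$ we have $H^4 = 0$, so Theorem \ref{t:square} imposes no condition.
\end{exm}

\begin{rem}\label{r:limits}
For the Lie algebras in \eqref{e:list}, the argument of Section \ref{s4} breaks down as follows. For $\mathfrak{sp}(2,1)$, the element $x = (1,1;1)$ has $r(x) = 2$ and produces the further type $\Lambda^2_0E \otimes S^2H$, which lies outside the instanton summand. For $\mathfrak{so}(2,n)$, primitive $(1,1)$-forms occur together with the K\"ahler class, and they have opposite signs in \eqref{e:HR}. For $\mathfrak{sl}_3(\R)$ and $\mathfrak{sl}_3(\C)$, the symmetric space has no parallel $4$-form. Theorem \ref{t:square} still holds for these lattices, but we do not know whether they are Frobenius stable.
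\end{rem}

\end{document}
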